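# The sharp Furstenberg set estimate for cinematic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every circular or cinematic $(u,v)$-Furstenberg set has Hausdorff dimension at least $\min\{u+v,\frac{3u+v}2,2u+\frac v3,u+1\}$. For parabolas this is sharp for all $u$ and $v$. It implies the circular Furstenberg conjecture of Green, Harris, Ou, Ren and Tammen, and it is strictly stronger than that conjecture throughout the intermediate range.

## 1. Introduction

Call a bounded family $\mathcal F\subset C^3[0,1]$ *cinematic* if
$$\|f-g\|_{C^3}\le K\sum_{i=0}^2|(f-g)^{(i)}(t)|\qquad(f,g\in\mathcal F,\ t\in[0,1]).\tag{1}$$
With the $C^3$ metric, $\mathcal F$ is bi-Lipschitz to a subset of $\mathbb R^3$. By the inverse function theorem, circles, sine waves, parabolas and the smooth cinematic families of [X] can be cut into countably many such families of arcs, after rotating and rescaling.

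A set $S\subset\mathbb R^2$ is a *$(u,v)$-Furstenberg set* if there is a set of curves of dimension at least $v$, each of which meets $S$ in dimension at least $u$. Throughout, $\dim$ is Hausdorff dimension, $0<u\le1$ and $0<v\le3$.

**Previous results.** Green, Harris, Ou, Ren and Tammen [GHORT] conjectured that, for circles and sine waves,
$$\dim S\ge\min\{u+v,\tfrac{5u+v}3,u+1\}.\tag{2}$$
The best known lower bounds were:

- $u+\min\{u,v\}$, by Fässler–Liu–Orponen [FLO] and Zahl [Za];
- $u+v/3$ for circles, by Liu [Li];
- $\min\{4u+v-3,u+1\}$, and for circles and sine waves also $\min\{2u+\frac{2v}3-1,u+1\}$, by [GHORT];
- $u+1$ when $2u+v\ge3$, by Xie [X].

These leave (2) open for $u<v<3-2u$. The recent estimates of [CSWZ] require an additional local non-concentration hypothesis, which we do not assume.

**New results.** Put
$$\alpha=\alpha(u,v)=\min\Big\{v,\ \frac{u+v}2,\ u+\frac v3,\ 1\Big\}.$$

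**Theorem 1.** *Every circular or cinematic $(u,v)$-Furstenberg set satisfies*
$$\dim S\ge u+\alpha=\min\Big\{u+v,\ \frac{3u+v}2,\ 2u+\frac v3,\ u+1\Big\}.$$
*For graphs of polynomials of degree at most two, the bound is attained for all $u,v$. For circles it is attained except possibly when $3u<v<3-3u$.*

This bound is strictly larger than (2) whenever $u<v<3-2u$. It gives $u+1$ as soon as $v\ge\max\{2-u,3-3u\}$, which improves Xie's threshold $3-2u$ for every $u<1$. We do not know the optimal bound for circles when $3u<v<3-3u$.

**Corollary 2.** *Let $\Gamma\in C^3([0,1],\mathbb R^3)$ satisfy $\det(\Gamma,\Gamma',\Gamma'')\neq0$. Let $E\subset\mathbb R^3$ be Borel with $\dim E=v$, and let $0<s\le\min\{v,1\}$. Then*
$$\dim\{t:\dim(\Gamma(t)\cdot E)<s\}\le\max\{0,\,2s-v,\,s-v/3\}.$$

This improves the bound $1+\frac{s-v}2$ of [GGM] and the bound $\frac{3s-v}2$ conjectured in [GHORT].

**Method.** We study the entropy of the 2-jet of a random curve, with a separate scale for each derivative. The linear Furstenberg theorem constrains the gradient of this entropy. Submodularity turns the gradient into a transport system, and we prove a minimum principle for such systems.

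Differentiating branching functions, and splitting them at contact points, are ideas from [OS, RW]. Submodularity for anisotropic partitions is used by Bénard and He [BH].

The only deep input is the following theorem. Call a set *$(\Delta,s,\eta)$-large* if it carries a probability measure giving mass at most $\Delta^{-\eta}r^s$ to each ball of radius $r\ge\Delta$. Our formulation follows from the original one by dyadic pigeonholing.

**Theorem RW** (Ren–Wang [RW, Theorem 4.1]). *Given $0<\lambda\le1$, $0<\kappa\le2$ and $\varepsilon,C>0$, there is $\eta>0$ such that the following holds for small $\Delta$. Let $\mathcal L\subset[-C,C]^2$ be $(\Delta,\kappa,\eta)$-large. For each $(A,B)\in\mathcal L$, let $\mathcal X_{A,B}\subset[0,1]$ be $(\Delta,\lambda,\eta)$-large. Then $\{(X,A+XB):(A,B)\in\mathcal L,\ X\in\mathcal X_{A,B}\}$ has $\Delta$-covering number at least $\Delta^{\varepsilon-\lambda-\min\{\kappa,(\kappa+\lambda)/2,1\}}$.*

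We prove the following discretized statement.

**Proposition 3.** *Let $\delta\to0$ along a sequence. For each $\delta$, let $(f,t)$ be a random element of $\mathcal F\times[0,1)$ such that, for all balls of radius $r\ge\delta$,*
$$\mathbb P(f\in B_r)\le\delta^{-o(1)}r^v,\qquad \mathbb P(t\in B_r\mid f)\le\delta^{-o(1)}r^u.$$
*If $(t,f(t))$ takes values in a union of at most $\delta^{-M-o(1)}$ squares of side $\delta$, then $M\ge u+\alpha$.*

## 2. The entropy function

Consider the convex cone
$$\Omega=\{y=(a_0,a_1,a_2;b):0\le a_0-a_1\le b,\ 0\le a_1-a_2\le b\}.$$
For $y\in\Omega$ put $t_b=\delta^b\lfloor\delta^{-b}t\rfloor$ and
$$Y(y)=\big(t_b,\ \lfloor\delta^{-a_i}f^{(i)}(t_b)\rfloor_{i=0,1,2}\big).$$
Say that one variable *determines* another if each value of the first is compatible with $O(1)$ values of the second. The symbols $\vee,\wedge$ denote coordinatewise maximum and minimum.

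Suppose $|(f-g)^{(i)}|\lesssim\delta^{a_i}$ at one point, for $i=0,1,2$. Then $\|f-g\|_{C^3}\lesssim\delta^{a_2}$ by (1). By Taylor's formula, the same three bounds hold within distance $O(\delta^b)$ of that point. Consequently:

- if $y\le y'$, then $Y(y')$ determines $Y(y)$, and each value of $Y(y)$ is compatible with $O(\delta^{-|y'-y|_1})$ values of $Y(y')$;
- the pair $(Y(y),Y(y'))$ determines $Y(y\vee y')$.

Let $I_y$ be the logarithm to base $\delta$ of the probability of the observed value of $Y(y)$. For finitely many $y$, pigeonholing gives an event of probability $\gtrsim1$ on which each $I_y$ is constant up to a prescribed error. Let these $y$ exhaust the rational points of $\Omega$, and let the error tend to zero, both sufficiently slowly. The resulting event has probability $\delta^{o(1)}$. Discard those $f$ for which its conditional probability is less than half its probability, and condition on what remains. This preserves the hypotheses of Proposition 3 and changes $I_y$ by $o(1)$ in probability.

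After passing to a subsequence, we may therefore assume that
$$I_y\to G(y)\quad\text{in probability}\tag{3}$$
for a constant $G(y)$. This holds first for rational $y$, and then for all $y\in\Omega$ by the comparisons above.

Writing $\mathbb H$ for entropy, we have $G(y)=\lim\mathbb H(Y(y))/\log(1/\delta)$. Hence $G$ is nondecreasing, 1-Lipschitz in the $\ell^1$ norm, and submodular:
$$G(y)+G(y')\ge G(y\vee y')+G(y\wedge y')\qquad\text{if }y,y',y\wedge y'\in\Omega.$$
It does not depend on $a_i$ in the range $a_i\le0$.

We may also assume that $U(b)=\lim\mathbb H(t_b\mid f)/\log(1/\delta)$ exists. The function $U$ is nondecreasing and 1-Lipschitz. Put $\rho=U'$. Since $Y(a;b)$ is a function of $(f,t_b)$, the difference $G(a;b)-U(b)$ is nondecreasing in $b$. The hypotheses give
$$G(\xi,\xi,\xi;0)\ge v\xi,\quad U(\xi)\ge u\xi\quad(0\le\xi\le1),\qquad G(1,0,-1;1)\le M.\tag{4}$$

Call the surface $\omega(\xi,b)=(\xi+b,\xi,\xi-b;b)$, $b>0$, the *wall*.

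**Lemma 4.** *For a.e. $(\xi,b)$, the function $G$ is differentiable at $\omega(\xi,b)$ relative to $\Omega$.*

*Proof.* Let $y_k$ be either of the coordinates $a_2,b$. For a.e. $c$, the derivative $\partial_kG$ exists at every interior point of $\Omega$ with $y_k=c$ and the other three coordinates rational. By submodularity, it is nonincreasing in those three coordinates.

Along the wall slice $y_k=c$, the other three coordinates increase strictly together. At a point of the slice, consider the infimum of $\partial_kG$ over rational points strictly below it and the supremum over those strictly above it. By monotonicity, these agree except at countably many points of the slice. Where they agree, with value $D_k$, submodularity sandwiches the increments and gives
$$G(y+he_k)-G(y)=D_kh+o(r)$$
for points of $\Omega$ within distance $r$ of the wall point.

By Rademacher's theorem, $G\circ\omega$ is differentiable a.e. Finally, any nearby $y\in\Omega$ reaches the wall within $\Omega$ by changing $a_2$ to $2a_1-a_0$ and then $b$ to $a_0-a_1$. The three resulting increments are linear up to $o(r)$. ∎

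Write the gradient as $(d_0,d_1,d_2;d_*)(\xi,b)$. Its entries lie in $[0,1]$, and $d_*\ge\rho(b)$.

**Lemma 5.** *Let $i\in\{0,1\}$. At a point of differentiability, if $d_*>0$ and $d_{i+1}>0$, then $d_i\ge\min\{1,d_{i+1}+d_*\}$.*

*Proof.* Let $(a;b)$ be the point, let $0<r<b$ be small, and put $\Delta=\delta^r$. Set $y=(a;b)$ if $i=1$, and $y=(a_0,a_1,a_2+r;b)$ if $i=0$. In each cell $Q$ of $Y(y)$ choose a curve $f_Q$, and put
$$A=\delta^{-a_i}(f-f_Q)^{(i)}(t_b),\quad B=\delta^{-a_{i+1}}(f-f_Q)^{(i+1)}(t_b),\quad X=\delta^{-b}(t-t_b).$$
These are bounded. By (1) and Taylor's formula,
$$\delta^{-a_i}(f-f_Q)^{(i)}(t_{b+r})=A+XB+O(\Delta).$$

Let $[\,\cdot\,]_\theta$ denote the grid cell of side $\Delta^\theta$, for $0\le\theta\le1$. Given $Q$:

- $([A,B]_\theta,[X]_{\theta'})$ and $Y(y+\theta r(e_i+e_{i+1})+\theta're_b)$ determine each other;
- $[X,A+XB]_1$ and $Y(y+re_i+re_b)$ determine each other.

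Put $\kappa=d_i+d_{i+1}$, and take $\eta\le\varepsilon$ from Theorem RW with $\lambda=d_*$. Fix $r$ small enough. By differentiability and (3), with probability $1-o(1)$ the observed cells satisfy
$$\mathbb P_Q([A,B]_\theta)\le\Delta^{\kappa\theta-\eta/4},\qquad \mathbb P_Q([X]_\theta\mid[A,B]_1)\le\Delta^{d_*\theta-\eta/4},$$
$$\mathbb P_Q([X,A+XB]_1)\ge\Delta^{d_*+d_i+\eta}$$
for all $\theta$ in a fixed finite $\eta/10$-net of $[0,1]$.

Choose $Q$ in which this event has probability at least $1/2$. Keep the cells $[A,B]_1$ in which it has conditional probability at least $1/4$. They have total probability at least $1/4$. The first two bounds supply the hypotheses of Theorem RW. The third bounds the resulting covering number by $O(\Delta^{-d_*-d_i-\eta})$.

Letting $\varepsilon\to0$ gives $d_i\ge\min\{\kappa,(\kappa+d_*)/2,1\}$. Since $\kappa>d_i$, the lemma follows. ∎

Define distributions on $\{b>0\}$ by
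$$\mu_1=-(\partial_b+\partial_\xi)d_2,\qquad\mu_0=\mu_1-\partial_bd_1.$$
If $G$ were smooth, the chain rule would give
$$\mu_1=-2G_{02}-G_{12}-G_{2b},\qquad\mu_0=-G_{01}-2G_{02}-G_{1b}-G_{2b},$$
$$\mu_0-(\partial_b-\partial_\xi)d_0=-G_{0b}-G_{1b}-G_{2b}.$$
All three are nonnegative by submodularity. In general, apply this to $\int G(y+\varepsilon z)\varphi(z)\,dz$, where $\varphi$ is a mollifier supported in the interior of $\Omega$. By Lemma 4, its gradient converges boundedly a.e. on the wall. So all three distributions are nonnegative measures.

## 3. A minimum principle

A *system* consists of measurable functions $d_0,d_1,d_2$ of $(\xi,b)\in\mathbb R\times(0,\infty)$ and $\rho$ of $b$, all with values in $[0,1]$, and Radon measures $\mu_0,\mu_1\ge0$. We require
$$(\partial_b-\partial_\xi)d_0\le\mu_0,\qquad\partial_bd_1=\mu_1-\mu_0,\qquad-(\partial_b+\partial_\xi)d_2\le\mu_1,\tag{5}$$
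and, almost everywhere and for $i=0,1$,
$$\rho(b)>0,\quad d_{i+1}>0,\quad d_i<1\quad\Longrightarrow\quad d_i\ge d_{i+1}+\rho(b).\tag{6}$$
Section 2 produced a system. Think of $b$ as time, and of $d_i$ as the density in *lane* $i$, which moves with velocity $i-1$.

By BV slicing [AFP, §3.11], $d_i$ has a representative that is right-continuous and locally BV along a.e. line of velocity $i-1$. Its derivative in that direction is the integral of the derivatives along these lines. We use these representatives. In particular, $\mu_0=\mu_1$ on every vertical line.

Fix a full-measure set of *generic* times $\tau$ at which (6) holds for a.e. $\xi$ and no measure in (5) charges the line $b=\tau$. For generic $\tau$ and any $a\in\mathbb R^3$ define
$$h_\tau(a)=\sum_{i=0}^2\int_0^{a_i+(i-1)\tau}d_i(\xi,\tau)\,d\xi+\mu_0(R)+\mu_1(L)+\mu_0(V),$$
where
$$R=\{\xi>a_1,\ \tau<b\le a_0-\xi\},\qquad L=\{\xi<a_1,\ \tau<b\le\xi-a_2\},$$
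$$V=\{\xi=a_1,\ \tau<b\le\min(a_0-a_1,a_1-a_2)\}.$$
Put $\operatorname{ht}(a)=\max(a_0-a_1,a_1-a_2)$. If $\operatorname{ht}(a)\ge\tau$, the *$\tau$-base* of $a$ is the curve
$$w(\xi)=\big((\xi+\tau)\wedge a_0,\ \xi,\ (\xi-\tau)\vee a_2\big),\qquad\xi\in J=[a_1\wedge(a_2+\tau),\ a_1\vee(a_0-\tau)].$$

Fix $0<\epsilon<1/10$ and let
$$\mathcal P(\sigma)=\{p\in[\epsilon,1-\epsilon]^3:0\le p_i-p_{i+1}\le\sigma,\ i=0,1\}.$$
Call $[\tau,T]$ *$\sigma$-good* if
$$h_\tau(a)-p\cdot a\ge\min_{\xi\in J}\big(h_\tau(w(\xi))-p\cdot w(\xi)\big)\tag{7}$$
whenever $p\in\mathcal P(\sigma)$ and $\tau\le\operatorname{ht}(a)\le T$.

**Duality.** Replace $d_i(\xi,b)$ by $1-d_{2-i}(-\xi,b)$, $p_i$ by $1-p_{2-i}$, and $a_i$ by $-a_{2-i}$. Reflect and interchange $\mu_0,\mu_1$. This preserves (5), (6), $\mathcal P(\sigma)$ and $h_\tau(a)-p\cdot a$.

**Schedules.** A *schedule* consists of generic times $\tau_0<\dots<\tau_N$, numbers $\rho_j$, and a measurable set $Z$. Each piece $I_j=[\tau_j,\tau_{j+1}]$ must be of one of two kinds:

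- $\rho_j=0$ and $|Z\cap I_j|=0$; or
- $5\epsilon<\rho_j\le\rho(\tau_j)$, $\ \rho\ge\rho_j$ on $I_j\setminus Z$, and $|Z\cap[\tau_j,b]|\le\frac\epsilon8(b-\tau_j)$ for all $b\in I_j$.

Put $c_j=(\rho_j-5\epsilon)_+$. Define $\Lambda$ by $\Lambda(\tau_0)=0$ and $\Lambda'=c_j\mathbf 1_{I_j\setminus Z}$ on $I_j$.

**Theorem 6 (minimum principle).** *Let $\sigma>0$ and $\tau_i<T\le\tau_N$. Suppose that $\Lambda(b)-\Lambda(\tau_i)\ge\sigma(b-\tau_i)$ for $b=T$ and for every $b=\tau_k\in(\tau_i,T)$. Then $[\tau_i,T]$ is $\sigma$-good.*

The difficulty is that $\rho$ may vanish for long periods, during which (6) says nothing. The proof is completed in Section 5.

**Lemma 7.** *If $\tau,\tau'$ are generic and $[\tau,\tau']$ and $[\tau',T]$ are $\sigma$-good, then $[\tau,T]$ is $\sigma$-good.*

*Proof.* Let $\nu_0,\nu_1\ge0$ be the differences between the two sides of the first and third relations in (5). Restrict all measures to a large bounded part of the strip $\tau<b<\tau'$. Integrating (5) along the lanes shows that, for bounded $a$ with $\operatorname{ht}(a)\ge\tau'$, the difference $h_\tau(a)-h_{\tau'}(a)$ is a constant plus
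$$\nu_0\{\xi+b\le a_0\}+\nu_1\{\xi-b\ge a_2\}+\mu_0\{a_0-b<\xi<a_1\}+\mu_1\{a_1<\xi<a_2+b\}.$$
The contributions of the line $\xi=a_1$ cancel.

Let $w$ lie on the $\tau'$-base of $a$. Then $\operatorname{ht}(w)=\tau'$, $w_0\le a_0$ and $w_2\ge a_2$. The third set for $w$ is empty unless $w_0=a_0$ and $w_1\le a_1$, and dually for the fourth. Thus each of the four sets for $w$ lies in the corresponding set for $a$. It follows that
$$h_\tau(a)-h_\tau(w)\ge h_{\tau'}(a)-h_{\tau'}(w).$$
The $\tau$-base of $w$ lies in that of $a$. Now apply (7) twice. ∎

## 4. Deforming a triple

Fix a generic $\tau$ and a triple $a^*$ with $\operatorname{ht}(a^*)\ge\tau$. Shift time so that $\tau=0$; this replaces $a$ by $(a_0-\tau,a_1,a_2+\tau)$. Write $h=h_0$, and let $w:J\to\mathbb R^3$ be the base of $a^*$.

Lane $i$ is *active* at $\xi$ if $w_i'(\xi)=1$. At most one lane is ever inactive in $J$: lane 0 on a final subinterval, or lane 2 on an initial one.

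For $x=(x_0,x_1,x_2)\in J^3$ with $x_2\le x_1\le x_0$, put
$$a(x)=(w_0(x_0),x_1,w_2(x_2)),\quad b(x)=\operatorname{ht}(a(x)),\quad l=x_1-x_2,\quad r=x_0-x_1.$$
The triple $a^*$ has this form. The base of $a(x)$ lies in $w([x_2,x_0])$.

The function $F_0=h\circ w$ is Lipschitz, and $F_0'$ is the sum of the active $d_i(\cdot,0)$. Take a piecewise linear $F$ whose slope lies between $0$ and the number of active lanes. Count $a_0^*$ and $a_2^*$ among its vertices. Put $e=|F'-F_0'|$, $P=p\cdot w$, and
$$H(x)=h(a(x))+\tfrac12\sum_{i=0,2}(F-F_0)(x_i)+2\int_{x_2}^{x_0}e,$$
$$\mathcal D(x,p)=\min_{[x_2,x_0]}(F-P)+p\cdot a(x)-H(x).$$

If (7) holds for $a(x)$, then $\mathcal D(x,p)\le0$. In particular, this is so when $b(x)=0$. Conversely, $\int e$ can be made arbitrarily small, so to prove (7) for $a^*$ it suffices to prove $\mathcal D\le0$ for every $F$. These definitions respect duality.

When $[x_2,x_0]$ shrinks, the correction $H-h\circ a$ decreases by at least the integral of $e$ over the removed part.

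Call $x$ *reduced* if lane 0 is active on $(x_1,x_0)$ and lane 2 is active on $(x_2,x_1)$. Then $b(x)=\max(l,r)$. If $x$ is not reduced, its interval can be shortened without changing $a(x)$ or decreasing $\mathcal D$.

We call $x\wedge m$ a *right cut* and $x\vee m$ a *left cut*. Put
$$\bar d_0(\gamma,b)=\sup_{0<s<b}d_0(\gamma-s,s),\qquad\underline d_2(\beta,b)=\inf_{0<s<b}d_2(\beta+s,s).$$

**Lemma 8.** *Let $x$ be reduced. The following statements and their duals hold.*

*(a) (Splitting.) For $m\in[x_2,x_0]$, we have $H(x)+F(m)\ge H(x\wedge m)+H(x\vee m)$. Hence, if $m$ minimizes $F-P$ on $[x_2,x_0]$, then*
$$\mathcal D(x,p)\le\mathcal D(x\wedge m,p)+\mathcal D(x\vee m,p).$$

*(b) (Initial bound.) Suppose $\rho(0)>0$, $p\in\mathcal P(\rho(0))$, $0\le\theta\le1$, and $F'\ge\theta P'$ on $(m,x_0)$. If $x_1\notin(m,x_0)$, then*
$$H(x)-H(x\wedge m)\ge\theta\,p\cdot\big(a(x)-a(x\wedge m)\big).$$

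*(c) (Cuts.) For $m\in[x_1,x_0]$ and $m\in[x_2,x_1]$ respectively,*
$$H(x)-H(x\wedge m)\ge\int_m^{x_0}\bar d_0(\gamma,\gamma-x_1)\,d\gamma,\qquad H(x\vee m)-H(x)\le\int_{x_2}^m\underline d_2(\beta,x_1-\beta)\,d\beta.$$

*(d) (Slides.) Put $\underline d_1(\xi)=\inf\{d_1(\xi,s\pm):\xi-x_2<s\le x_0-\xi\}$. If $x_1<y\le\frac{x_0+x_2}2$, then*
$$H(x_0,y,x_2)-H(x)\le\int_{x_1}^y\underline d_1.$$
*Dually, if $\frac{x_0+x_2}2\le y<x_1$, then*
$$H(x)-H(x_0,y,x_2)\ge\int_y^{x_1}\max_\pm d_1(\xi,(\xi-x_2)\pm)\,d\xi.$$

*(e) (Contraction.) If $l=r=b$, $0<b'<b$ and $x'=(x_2+2b',x_2+b',x_2)$, then*
$$H(x)-H(x')\ge\int_{b'}^b\big(2\bar d_0(x_2+2s,s)+d_1(x_2+s,s-)\big)\,ds.$$

*Proof.* (a) The integrals in $h$ and the correction terms give equality. The sets $R,L,V$ of the two cuts are disjoint subsets of those of $x$.

(b) Let $0,\dots,k$ be the coordinates lowered by the cut. The argument for (a) shows that $h$ decreases by at least the integral over $(m,x_0)$ of the sum of the active $d_i(\cdot,0)$ with $i\le k$.

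If $d_j>\theta p_j$ for some active $j>k$, then (6) gives $d_i\ge\theta p_i$ for all $i\le k$. Otherwise, the sum of $d_i-\theta p_i$ over active $i\le k$ is at least $F_0'-\theta P'\ge-e$. The correction term absorbs $e$.

(c) The right cut removes $\{\xi>x_1,\ m<\xi+b\le x_0\}$ from $R$. By (5), $\mu_0$ dominates the positive variation of $d_0$ along lane 0. This gives the first inequality, and the second is its dual.

(d) The segment $V$ becomes part of the new $L$, and the new $V$ was part of $R$. So $h$ increases by at most
$$\int_{x_1}^yd_1(\xi,0)\,d\xi+\mu_1\{0<b\le\xi-x_2\}-\mu_0\{0<b\le x_0-\xi\},$$
with both sets restricted to $x_1<\xi<y$. Now use $\partial_bd_1=\mu_1-\mu_0$ up to time $\xi-x_2$. After that time, $\mu_0$ dominates the negative variation of $d_1$.

(e) Write the measure part of $h$ as $\mu_0(R\cup L\cup V)+(\mu_1-\mu_0)(L)$, and subtract the same expression for $x'$. The segment $\{(x_2+s,s):b'<s<b\}$ contributes its $\mu_1$-measure, which we discard. Estimate the remaining $\mu_0$-term as in (c), and integrate $\partial_bd_1$ for the other term. ∎

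For $c>0$, say that $x$ has a *$c$-particle* if $l>0$ and $\underline d_2(\beta,x_1-\beta)\ge c$ on a set of positive measure in every right neighbourhood of $x_2$.

**Lemma 9.** *(a) If $x$ has a $c$-particle, then for a.e. $s\in(0,l)$ with $\rho(s)>0$,*
$$d_1(x_2+s,s-)\ge1\wedge(c+\rho(s)),\qquad\bar d_0(x_2+2s,s)\ge1\wedge(c+2\rho(s)).$$

*(b) Suppose $r>l$, and $\underline d_1\ge c>0$ on a set of positive measure in every right neighbourhood of $x_1$. Then $\bar d_0(x_1+s,s)\ge1\wedge(c+\rho(s))$ for a.e. $s\in(l,r)$ with $\rho(s)>0$.*

*Proof.* Put $\pi_k=\mathbf 1_{\rho>0}\,(1\wedge(c+k\rho))$. For (a), choose $\beta_n\downarrow x_2$ in the given set such that (6) holds a.e. on the line $\xi-b=\beta_n$. Then, for a.e. $\xi$ and $\gamma$ in the relevant ranges,
$$d_1(\xi,\xi-\beta_n)\ge\pi_1(\xi-\beta_n),\qquad\bar d_0\big(\gamma,\tfrac{\gamma-x_2}2\big)\ge\pi_2\big(\tfrac{\gamma-\beta_n}2\big).$$
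Translation is continuous in $L^1$, so the right sides converge a.e. along a subsequence. Part (b) is the same argument with vertical lines $\xi_n\downarrow x_1$. ∎

**Extremal counterexamples.** Write $x'\preceq x$ if $[x_2',x_0']\subset[x_2,x_0]$ and $b(x')\le b(x)$. Write $x'\prec x$ if, in addition, one of these is strict.

If $x^n\to x$ is $\preceq$-decreasing, then $H(x)\le\liminf H(x^n)$. Indeed, each point of $R$ or $L$ eventually lies in $R^n$ or $L^n$ respectively. Also $V\subset R^n\cup L^n\cup V^n$, and $\mu_0=\mu_1$ on $V$.

Let $\Phi$ be $\mathcal D$ plus an upper semicontinuous function, on a compact set of admissible pairs $(x,p)$. If $\Phi\le0$ fails, there is an *extremal counterexample*. This is a pair with $\Phi(x,p)>0$ such that:

- **(E1)** $\Phi(x',p')\le0$ for admissible pairs with fewer vertices of $F$ in $(x_2',x_0')$;
- **(E2)** $\Phi(x',p')<\Phi(x,p)$ for admissible pairs with $x'\prec x$.

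To find one, start with a counterexample having the fewest vertices, with value $\Phi_0$. Within $\{\Phi\ge\Phi_0\}$, successively choose $x^{n+1}\preceq x^n$ minimizing $x_0-x_2+b(x)$ up to an error $1/n$. Any subsequential limit of these pairs is extremal. In each application below, (E2) implies that $x$ is reduced, and $\Phi>0$ implies $b(x)>0$.

## 5. Proof of the minimum principle

Lemma 10 treats a single piece. Lemma 11 treats the extreme vectors $p$. Lemma 12 extends a good interval across a piece of lower density. In each proof, time is shifted so that the interval starts at $0$.

**Lemma 10.** *If $c_j>0$, then $I_j$ is $c_j$-good.*

*Proof.* Fix $p\in\mathcal P(c_j)$, and put $\kappa(b)=\epsilon b/2-4|Z\cap[0,b]|\ge0$. Take an extremal counterexample to $\mathcal D+\kappa(b(x))\le0$ on $\{b(x)\le|I_j|\}$. By duality, assume $b=l\ge r$.

By Lemma 8(c), a left cut at $m$ changes $\mathcal D+\kappa$ by at least $\int_{x_2}^m(p_2-\epsilon/2-\underline d_2)$. So (E2) shows that $x$ has a $(p_2-\epsilon/2)$-particle. Off $Z$, the two lower bounds in Lemma 9(a) are then at least $p_1+\epsilon/2$ and $p_0$.

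Reduce the height to a nearby $b'<b$, by a left slide if $l>r$ and by a contraction if $l=r$. This changes $\mathcal D$ by at least
$$\tfrac\epsilon2|[b',b]\setminus Z|-3|[b',b]\cap Z|\ge\kappa(b)-\kappa(b'),$$
contradicting (E2). ∎

Define $U_*$ by $U_*(0)=0$ and $U_*'=\rho_j-4\cdot\mathbf 1_Z$ on $I_j$. Note that $U_*'\le\rho$.

**Lemma 11.** *Let $\tau_i=0$, $p=(1-\epsilon,p_1,\epsilon)\in\mathcal P(\rho(0))$, and $\varsigma=\max(p_1,1-p_1)$. Suppose $W(b):=U_*(b)-\varsigma b\ge0$ on $[0,T]$. Then $\mathcal D(x,p)\le0$ whenever $b(x)\le T$.*

*Proof.* With $a=a(x)$, call $x$ *left-marked* if $b(x)=a_1-a_2$ and
$$\max_\pm d_1(a_2+s,s\pm)\ge\rho(s)\quad\text{for a.e. }s\in(0,b(x)).$$
Define *right-marked* dually, and call $x$ *marked* if either holds. These conditions are closed, because $\max_\pm d_1(\xi,s\pm)$ is upper semicontinuous in $s$ and translates of $\rho$ converge in $L^1$. By Lemma 9(a), if $b=l$ and $x$ has a $c$-particle, then $x$ is left-marked.

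Take an extremal counterexample to
$$\Phi:=\mathcal D+W(b(x))\mathbf 1_{\rm marked}\le0.$$

*Step 1: $l=r$, and $x$ is marked on both sides.* Suppose $x$ is unmarked, say with $b=l$. Then it has no $\epsilon$-particle, so by Lemma 8(c) a small left cut does not decrease $\Phi$. This contradicts (E2). So $x$ is marked, say left-marked.

If $l>r$, a small left slide keeps $x$ left-marked. It changes $\mathcal D$ by at least $\int_{b'}^b(\rho-p_1)\ge W(b)-W(b')$, again contradicting (E2). Hence $l=r$.

Right cuts with $m\ge x_1$ preserve $b$ and the left mark, so they must decrease $\mathcal D$. By the dual of the first argument, $x$ is right-marked. Therefore small left cuts also decrease $\mathcal D$, and $x$ has an $\epsilon$-particle.

*Step 2: the shape of $F-P$.* No interior vertex $m$ minimizes $F-P$ on $[x_2,x_0]$. Otherwise one of the two cuts at $m$ is marked and has height $b$, and Lemma 8(a) with (E1) gives $\Phi\le0$.

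Since small cuts decrease $\mathcal D$, Lemma 8(b) with $\theta=1$ and its dual give
$$k_L:=(F-P)'(x_2+)>0,\qquad k_R:=-(F-P)'(x_0-)>0.$$
Thus the minimum is attained only at endpoints. By duality, assume $k_L\ge k_R$.

*Step 3: a bound on lane 2.* Let $I_j$ contain the times just before $b$. Suppose $\rho_j>0$ and $x$ has a $c$-particle with $c=\max(\epsilon,1-2\rho_j)$. By Lemmas 8(e) and 9(a), a small contraction changes $\mathcal D$ by at least
$$(\rho_j-p_1)|[b',b]\setminus Z|-3|[b',b]\cap Z|\ge W(b)-W(b').$$
It keeps the left mark, which contradicts (E2). Since $x$ does have an $\epsilon$-particle, we conclude that
$$\underline d_2(\beta,x_1-\beta)\le1-2\rho_j\quad\text{for a.e. }\beta\text{ slightly larger than }x_2.$$
This also holds trivially when $\rho_j=0$.

*Step 4: cutting both sides.* Choose a small $\eta>0$ such that $\beta=x_2+\eta$ satisfies $\underline d_2(\beta,x_1-\beta)>0$, and (6) holds a.e. on the line $\xi-b=\beta$. Then
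$$x'=(x_0-\eta k_L/k_R,\ x_1,\ x_2+\eta)$$
is left-marked, with height $b-\eta$. Since $P'=1+p_1$, passing from $x$ to $x'$ has these effects:

- The minimum of $F-P$ increases by $k_L\eta$.
- The right cut decreases $p\cdot a-H$ by at most $k_L\eta/(1+p_1)$, by Lemma 8(b).
- The left cut decreases $p\cdot a-H$ by at most $\zeta\eta$, where $\zeta=\min\{k_L/(2-p_1),\,1-2\rho_j\}$. This uses the dual of Lemma 8(b), and Lemma 8(c) with Step 3.
- $W$ increases by at least $(\varsigma-\rho_j)\eta\ge\varsigma(1-2\rho_j)\eta\ge\varsigma\zeta\eta$.

The total change in $\Phi$ is at least
$$\eta k_L\Big(\frac{p_1}{1+p_1}-\frac{\min(p_1,1-p_1)}{2-p_1}\Big)\ge0.$$
This contradicts (E2). ∎

**Lemma 12.** *Let $\tau_i=0$, $i<j$ and $\tau_j\le T_1<T\le\tau_{j+1}$. Put $\bar\sigma(b)=(\Lambda(b)-\Lambda(0))/b$. Suppose that $\bar\sigma(T)>c_j$, that $\bar\sigma(T_1)\le\bar\sigma(\tau_k)$ for $i<k\le j$, and that $[0,T_1]$ is $\bar\sigma(T_1)$-good. Then $[0,T]$ is $\bar\sigma(T)$-good.*

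*Proof.* Put $\sigma(b)=\bar\sigma(b\vee T_1)$. Since $\Lambda'\le c_j<\bar\sigma(T)$ on $I_j$, the function $\sigma$ is strictly decreasing on $[T_1,T]$. Also $0<\sigma\le\bar\sigma(\tau_{i+1})\le c_i\le\rho(0)$, so Lemma 8(b) is available.

Call $(x,p)$ admissible if $b(x)\le T$ and $p\in\mathcal P(\sigma(b(x)))$. For fixed $p$, admissibility is preserved under $\preceq$. Take an extremal counterexample to $\mathcal D\le0$. By hypothesis, $b=b(x)>T_1$.

*Step 1: we may assume $p_0<1-\epsilon$.* Suppose $p_0=1-\epsilon$ and $p_2=\epsilon$. Then $\sigma(b)\ge1/4$, and
$$\max(p_1,1-p_1)\le\sigma(b)+\epsilon\le(1+4\epsilon)\sigma(b).$$
Let $C(s)$ be the piecewise linear function with $C(0)=0$ and slope $c_k$ on $I_k$. We have $C(s)\ge\sigma(b)s$ at the breakpoints below $b$ and at $s=b$, hence on all of $[0,b]$. The definition of a schedule gives $U_*\ge(1+4\epsilon)C$. So Lemma 11 gives $\mathcal D\le0$, a contradiction. By duality we may now assume $p_0<1-\epsilon$.

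*Step 2: the shape of $F-P$.* By Lemma 8(a) and (E1), no interior vertex minimizes $F-P$. By Lemma 8(b) and (E2), $(F-P)'(x_2+)>0>(F-P)'(x_0-)$. So only endpoints are minimizers.

In fact both endpoints are minimizers. If only $x_0$ were, a small right cut would raise the minimum by $(P'-F')(x_0-m)$. By Lemma 8(b) with $\theta=F'/P'$, it would decrease $p\cdot a-H$ by no more than this, contradicting (E2). The other case is dual.

Translate and subtract constants so that $x_2=0$, $w(0)=0$ and $F(0)=0$. Then $F>P$ on $(0,x_0)$, with equality at both ends.

*Step 3: enlarging $p$.* Take $b'<b$ close to $b$, and put $\lambda=\sigma(b')/\sigma(b)>1$. Then $\lambda p\in\mathcal P(\sigma(b'))$. By Step 2, there is $m<x_0$, tending to $x_0$ as $b'\to b$, such that $F\ge\lambda P$ on $[0,m]$ and $F(m)=\lambda P(m)$.

It suffices to find $x'$ with $x_2'=0$, $x_0'\le m$, $b(x')\le b'$ and
$$H(x)-H(x')\ge p\cdot\big(a(x)-\lambda a(x')\big).\tag{8}$$
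Indeed, $(x',\lambda p)$ is then admissible and $\mathcal D(x',\lambda p)\ge\mathcal D(x,p)$, contradicting (E2). Unchanged coordinates of $a$ contribute nonpositive terms to the right side of (8).

We use two computations. Let $\theta=F'/P'$ on $(m,x_0)$. Since $F(x_0)-F(m)=P(x_0)-\lambda P(m)$,
$$\theta(x_0-m)=x_0-m-(\lambda-1)P(m)/P'(m).$$
If lane 0 is active throughout $(0,x_0)$, then $P$ is convex there. If lane 2 is, then $P$ is concave. In these two cases, respectively,
$$\theta(x_0-m)\ge x_0-\lambda m,\qquad\theta(x_0-m)\le x_0-\lambda m.\tag{9}$$

Next, $b-\lambda b'=\frac{c_j}{\sigma(b)}|[b',b]\setminus Z|$. For $0\le n<k\le2$ we have $p_n\le p_k+(k-n)\sigma(b)$. Since $c_j<\sigma(b)$, it follows that
$$p_n(b-\lambda b')\le\int_{b'}^b\mathbf 1_{\rho>0}\,\big(1\wedge(p_k+(k-n)\rho)\big).\tag{10}$$

*Case $r>l$.* If $m\le x_1+b'$, take $x'=x\wedge m$. Lemma 8(b) and the first inequality in (9) give (8).

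Otherwise take $x'=x\wedge(x_1+b')$. By (E2), small right slides decrease $\mathcal D$. So Lemma 8(d) shows that Lemma 9(b) applies with $c=p_1$. By Lemma 8(c) and (10), $H$ decreases by at least $p_0(b-\lambda b')\ge p_0(x_0-\lambda x_0')$. This gives (8).

*Case $l\ge r$.* By (E2) and Lemma 8(c), $x$ has a $p_2$-particle, so Lemma 9(a) applies. There are three possibilities.

- If $m>2b'$, then $l=r$, because $b'$ is close to $b$. Take $x'=(2b',b',0)$. By Lemma 8(e) and (10), $H$ decreases by at least $(2p_0+p_1)(b-\lambda b')$. This is (8).
- If $b'<m\le2b'$, take $x'=(m,b',0)$. When $l=r$, cut first and then slide. When $l>r$, slide first and then cut. By Lemma 8(d) and (10), the slide decreases $H$ by at least $p_1(b-\lambda b')$. If lane 0 is active throughout, the cut decreases $H$ by at least $p_0(x_0-\lambda m)$, by Lemma 8(b) and (9). Otherwise the cut leaves $a$ unchanged and does not increase $H$. In both cases (8) holds.
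- If $m\le b'$, then $r=0$. Take $x'=(m,m,0)$. By Lemma 8(b) and the second inequality in (9), $H$ decreases by at least
$$\theta(P'-p_2)(x_0-m)\ge P(x_0)-\lambda P(m)-p_2(x_0-\lambda m).$$
This is the right side of (8). ∎

*Proof of Theorem 6.* Let $T\in(\tau_j,\tau_{j+1}]$, and induct on $j-i$. If $i=j$, then $\sigma\le c_j$ and Lemma 10 applies. If $i<j$ and $\sigma\le c_j$, use the induction hypothesis on $[\tau_i,\tau_j]$ together with Lemmas 10 and 7.

Suppose $i<j$ and $\sigma>c_j$. Shift so that $\tau_i=0$, and define $\bar\sigma$ as in Lemma 12. Choose $k\in(i,j]$ minimizing $\bar\sigma(\tau_k)$, and call the minimum $\sigma_1$. Then $\sigma_1\ge\sigma$. Let $T_1$ be the last point of $[\tau_j,T]$ with $\bar\sigma(T_1)\ge\sigma_1$.

The chords of $\Lambda$ from $\tau_k$ to $T_1$ and to the breakpoints in between have slope at least $\sigma_1$. By induction, $[\tau_i,\tau_k]$ and the possibly degenerate interval $[\tau_k,T_1]$ are $\sigma_1$-good. By Lemma 7, so is $[\tau_i,T_1]$. If $T_1=T$ we are done. Otherwise $\bar\sigma(T_1)=\sigma_1$, and Lemma 12 applies. ∎

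## 6. Proofs of the main results

*Proof of Proposition 3.* Use the system from Section 2. Require also that, at generic times, the $d_i$ agree a.e. with the gradient in Lemma 4.

By Lebesgue differentiation and Vitali's covering theorem, all but $\epsilon$ of $(0,1)$ is covered by finitely many disjoint intervals $[\tau,\tau']\subset(0,1)$ with generic endpoints such that
$$\big|\{s\in[\tau,b]:|\rho(s)-\rho(\tau)|>\epsilon\}\big|\le\tfrac\epsilon8(b-\tau)\qquad(\tau\le b\le\tau').$$
If $\rho(\tau)>6\epsilon$, put $\rho_j=\rho(\tau)-\epsilon$ on this interval and include the displayed set in $Z$. On the other intervals, and in the gaps, put $\rho_j=0$. This is a schedule with $\tau_0\le\epsilon$, $\tau_N\ge1-\epsilon$ and $|\Lambda-U|=O(\epsilon)$.

Let $\sigma=u-\sqrt\epsilon$. Let $\tau$ be a breakpoint minimizing $\Lambda(\tau)-\sigma\tau$. This minimum is nonpositive, so (4) gives $\tau=O(\sqrt\epsilon)$. By Theorem 6, $[\tau,\tau_N]$ is $\sigma$-good.

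Put $q_i=(\alpha-iu)_+$. Then
$$q_0+q_1+q_2=\max\{\alpha,\,2\alpha-u,\,3\alpha-3u\}\le v.$$
The vector with entries $p_i=\epsilon+(1-2\epsilon)(\sigma/u)q_i$ lies in $\mathcal P(\sigma)$, and $p=q+O(\sqrt\epsilon)$.

Apply (7) to $a=(\gamma,0,0)$, with $\gamma\in(\tau_N-\epsilon,\tau_N)$. On its base, (4) gives
$$h_\tau(w(\xi))=G(\omega(\xi,\tau))+O(\tau)\ge v\xi-O(\tau).$$
Therefore
$$h_\tau(\gamma,0,0)\ge\alpha-O(\sqrt\epsilon).\tag{11}$$

For our system, $\partial_b(d_1+d_2)+\partial_\xi d_2=-\mu_0$, and $d_1=d_2=0$ for $\xi<0$. Integrate this identity over $\{b>\tau,\ \xi+b\le\gamma\}$. For a.e. $\gamma$ we obtain
$$\mu_0(R)\le\int_0^{\gamma-\tau}(d_1+d_2)(\xi,\tau)\,d\xi-\int_\tau^\gamma(d_1+2d_2)(\gamma-b,b)\,db.$$
Let $\Psi(\xi,b)=G(\omega(\xi,b))-U(b)$. Since $d_*\ge\rho$, we have $\frac d{db}\Psi(\gamma-b,b)\ge-(d_1+2d_2)$. The sets $L$ and $V$ are empty, so
$$h_\tau(\gamma,0,0)\le\Psi(\gamma-\tau,\tau)-\int_\tau^\gamma(d_1+2d_2)(\gamma-b,b)\,db+O(\tau)\le\Psi(0,\gamma)+O(\tau).$$
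Combine this with (11) and let $\epsilon\to0$. We get $\alpha\le\Psi(0,1)\le M-u$. ∎

We use the discrete Frostman lemma [FO, Proposition A.1]. It states that a bounded set in Euclidean space with $\mathcal H^s_\infty\ge c$ contains $\gtrsim c\delta^{-s}$ points, of which $O((r/\delta)^s)$ lie in any ball of radius $r\ge\delta$.

*Proof of the lower bound in Theorem 1.* Fix $0<u'<u$, $0<v'<v$ and $M>\dim S$. By countable stability, we may work with a single family satisfying (1). There are $c>0$ and $E\subset\mathcal F$ with $\mathcal H^{v'}_\infty(E)>0$ such that $\mathcal H^{u'}_\infty\{t:(t,f(t))\in S\}\ge c$ for all $f\in E$.

For any $k_0$, cover $S$ by dyadic squares of sides $2^{-k}$, $k\ge k_0$, with at most $2^{kM}$ squares of side $2^{-k}$. Use subadditivity of content twice. This gives $k\ge k_0$ and a subset of $E$ of $v'$-content $\gtrsim k^{-2}$, each of whose curves meets the squares of side $\delta=2^{-k}$ in $u'$-content $\gtrsim k^{-2}$.

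The discrete Frostman lemma now supplies the random pair in Proposition 3. Hence $M\ge u'+\alpha(u',v')$. Let $u'\uparrow u$, $v'\uparrow v$ and $M\downarrow\dim S$. ∎

*Proof of sharpness.* We combine Elekes's grid construction with the standard lacunary construction of fractal sets. If $\delta_k\to0$ fast enough, $0<s\le1$, and $N_k$ are integers with $\delta_k^{-s}\le N_k\lesssim\delta_k^{-s}$, then
$$\mathcal C(N_k)=\{x\in[0,1]:\operatorname{dist}(x,N_k^{-1}\mathbb Z)\le\delta_k\text{ for all }k\}$$
has dimension $s$ (see [Fa, Example 4.7]). Put $m_k=\lceil\delta_k^{-u}\rceil$ and $X=\mathcal C(m_k)$.

If $\alpha=1$, the set $(X+\mathbb Q)\times\mathbb R$ has dimension $u+1$ and meets every circle and every polynomial graph in dimension $u$.

If $\alpha<1$, let $j\le2$ be the largest index with $\alpha>ju$, and put $n_k=\lceil\delta_k^{ju-\alpha}\rceil$. Take the polynomials $\sum_{i\le j}z_it^i$ with $z_i\in\mathcal C(n_km_k^{j-i})$. They form a set of dimension at least $\sum_{i\le j}(\alpha-iu)=v$.

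On $X$, their values lie within $O(\delta_k)$ of $(n_km_k^j)^{-1}\mathbb Z$. So the union of their graphs over $X$ is covered by $O(\delta_k^{-u-\alpha})$ squares of side $\delta_k$, and has dimension at most $u+\alpha$.

If $v\le3u$, then $j\le1$ and these graphs are lines. Inversion about $(0,-1)$ turns them into circles and preserves all the dimensions involved. ∎

*Proof of Corollary 2.* The functions $t\mapsto\Gamma(t)\cdot z$, with $z$ bounded, form a cinematic family. Suppose the claim fails. Then there are $u>\max\{0,2s-v,s-v/3\}$ and $s'<s$ such that $\Theta=\{t:\dim(\Gamma(t)\cdot E)<s'\}$ has positive $u$-content. Since $\alpha(u,v)\ge s$, we can choose $v'<v$ with $\alpha(u,v')>s'$. Let $\nu$ be a compactly supported $v'$-Frostman probability measure on $E$.

Pigeonholing as above gives arbitrarily small $\delta$ and a set of $\delta^{-u+o(1)}$ points of $\Theta$ as in the discrete Frostman lemma. Each such $t$ has a set $E_t$ with $\nu(E_t)=\delta^{o(1)}$ whose projection is covered by $\delta^{-s'}$ intervals of length $\delta$.

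Choose $z\sim\nu$ and, independently, $t$ uniformly from these points. Condition on $z\in E_t$, discarding those $z$ for which this event has less than half its average probability. Proposition 3 gives $u+s'\ge u+\alpha(u,v')$, a contradiction. ∎
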